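# A short proof of the quaternionic Goldberg conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fowdar proved that a closed $\mathrm{Sp}(2)\mathrm{Sp}(1)$-structure on a compact Einstein 8-manifold is quaternion-Kähler if the Einstein constant is non-negative, or negative and suitably pinched. His proof rests on an identity obtained by computer algebra. We give a short proof by hand: we regard the curvature as a curvature tensor on half-spinors and integrate its Laplacian against a projection. The method also removes the assumption on the Einstein constant.

## 1. Introduction

Throughout, $M$ is a compact 8-manifold without boundary, with an $\mathrm{Sp}(2)\mathrm{Sp}(1)$-structure. We write $g$ for its metric, $\nabla$ for the Levi-Civita connection and $\Omega=\frac12\sum_{a=1}^3\omega_a\wedge\omega_a$ for the fundamental form, which is self-dual. The intrinsic torsion $T$ vanishes exactly when $\nabla\Omega=0$, and $|T|^2=\sum T_{i,jk}^2$. We assume
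$$d\Omega=0,\qquad \mathrm{Ric}=\lambda g .$$

**Known results.** In dimensions $4n\ge12$, a closed fundamental form is parallel (Swann [Sw]). In dimension 8 this fails, even on compact manifolds (Salamon [Sa]). The quaternionic Goldberg conjecture says that it holds for Einstein metrics. The best previous result is the following analogue of Sekigawa's theorem on almost Kähler manifolds [Se].

**Theorem A** (Fowdar [F]). *If $\lambda\ge0$, then $\nabla\Omega=0$. The same holds if $\lambda>-\frac7{24}|T|^2$ at every point where $T\ne0$.*

The proof in [F], the only one I know of, combines a Yang–Mills identity with a Chern–Weil identity. It then counts invariants of $T$ and its derivative, reduces 21 of them to 16, and finds their coefficients by evaluating on test tensors in Maple.

**What is new.** We prove Theorem A without counting invariants or using a computer. The case $\lambda\geq0$ follows from one integration by parts (§§2–3). A second one gives the pinching statement with the same constant (§4). No result of [F] is used.

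The difference of our two identities is a sum of squares that does not contain $\lambda$. Its equality case (§5, not needed for Theorem A) gives the whole conjecture for compact manifolds.

**Theorem B.** *For every value of $\lambda$, we have $\nabla\Omega=0$.*

Triality was applied to these structures by Witt [Wi]. The integration by parts in §3 is modelled on LeBrun's argument in dimension four [L], which pairs the Weitzenböck formula for $W^+$ with $\omega\otimes\omega$.

## 2. The structure as a bundle of spinors

We identify vectors with 1-forms, and 2-forms with skew endomorphisms, by
$$(x\wedge y)z=\langle x,z\rangle y-\langle y,z\rangle x,\qquad \langle A,B\rangle=-\tfrac12\operatorname{tr}AB .$$
Thus $\langle A,x\wedge y\rangle=\langle Ax,y\rangle$. The curvature operator $\mathcal R$ is defined by $[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}=-\mathcal R(X\wedge Y)$. We write $e_i$ for an orthonormal frame of $TM$ and put $\Delta=-\nabla^*\nabla$. Repeated indices are summed, and the squared norm of an array is the sum of the squares of all its entries.

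### Three standard facts

**(i)** The group $\mathrm{Sp}(2)\mathrm{Sp}(1)$ lifts to $\mathrm{Spin}(8)$ and acts on one half-spin representation as $\mathrm{SO}(3)\times\mathrm{SO}(5)$; see [Wi, §2]. So $M$ has real half-spinor bundles $S^\pm$ of rank 8, and
$$S^+=V\oplus W,\qquad \operatorname{rank}V=3,\quad\operatorname{rank}W=5 .$$
Let $P$ be the orthogonal projection onto $V$.

**(ii)** The spin representation $X\wedge Y\mapsto\frac14(XY-YX)$ is a parallel isomorphism of Lie algebras $\Lambda^2TM\cong\Lambda^2S^+$. It preserves Killing forms, so it is an isometry. We identify these bundles.

The Weyl tensors form the only 300-dimensional irreducible summand of $S^2\mathfrak{so}(8)$, so they correspond to Weyl tensors on $S^+$. Since $\mathcal R=\frac\lambda7\mathrm{Id}+\mathrm{Weyl}$, *the operator $\mathcal R$ is also an algebraic curvature tensor on $S^+$, with Einstein constant $\lambda$.*

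Let $s_1,s_2,s_3$ and $s_4,\dots,s_8$ be orthonormal frames of $V$ and $W$. Our index ranges are
$$a,b,c,d,e,f\in\{1,2,3\},\qquad k,m,n\in\{4,\dots,8\},\qquad p,q,v,w\in\{1,\dots,8\}.$$
Put $E_{pq}=s_p\wedge s_q$ and $r_{pqvw}=\langle\mathcal RE_{pq},E_{vw}\rangle$. Then $r$ satisfies the first Bianchi identity, and $r_{pvqv}=\lambda\delta_{pq}$.

**(iii)** On an Einstein manifold, $\Delta\mathcal R+Q=2\lambda\mathcal R$ [B, Proposition 3]. Here $Q=2(\mathcal R^2+\mathcal R^\#)$, where $\mathcal R^\#$ is Hamilton's Lie algebra square [H]. This expression uses only the bracket and inner product of $\mathfrak{so}(8)$. Hence the usual component formula for $Q$ also holds on $S^+$. In particular,
$$Q_{abab}=r_{abpq}r_{abpq}+2r_{apaq}r_{bpbq}-2r_{apbq}r_{bpaq}.\tag{1}$$

### Closedness

Define $\gamma_p:TM\to S^-$ by $\gamma_pX=X\cdot s_p$, and extend it to a symmetric endomorphism of $TM\oplus S^-$. Polarising $|X\cdot s|=|X||s|$ shows that the $\gamma_p$ are anticommuting involutions. For $p\neq q$ we have
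$$\langle E_{pq}X,Y\rangle=\langle (X\wedge Y)s_p,s_q\rangle=\tfrac12\langle X\cdot s_p,Y\cdot s_q\rangle,$$
so $E_{pq}=\frac12\gamma_q\gamma_p$ on $TM$. The involution $\gamma_1\cdots\gamma_8$ commutes with $\mathfrak{so}(TM)$, so it equals $\pm1$ on $TM$.

The second fundamental form of $V$ consists of the fifteen 1-forms $\tau^{am}=\langle\nabla s_a,s_m\rangle$. Since $\mathfrak{sp}(1)\oplus\mathfrak{sp}(2)=\Lambda^2V\oplus\Lambda^2W$, we have
$$T=\tau^{am}\otimes E_{am}.$$
The canonical connection $\nabla^c=\nabla-T$ preserves $V$ and $W$. Unless stated otherwise, we compute derivatives at a given point in a frame with $\nabla^cs_p=0$ at that point. There,
$$\nabla_is_a=\tau_i^{am}s_m,\qquad \nabla_is_m=-\tau_i^{am}s_a.\tag{2}$$
In any frame, $\nabla_iP=\tau^{am}_i(s_a\otimes s_m+s_m\otimes s_a)$.

**Lemma 1.** *We have $\gamma_a\tau^{am}=0$ and $\gamma_m\tau^{am}=0$. Consequently,*
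$$E_{an}\tau^{am}=0,\qquad E_{bm}\tau^{am}=0,\qquad 2E_{ab}\tau^{bm}=\tau^{am}=2E_{mn}\tau^{an}.\tag{3}$$

*Proof.* In the Clifford algebra, $\Omega=6+\frac12\sum\omega_a\cdot\omega_a$. The sum is a Casimir operator of $\mathfrak{sp}(1)$, equal to $-32$ on $V$ and to $0$ on $W$. So $\Omega$ acts on $S^+$ as $6-16P$.

As $\Omega$ is closed and self-dual, $e_i\cdot\nabla_i\Omega=(d+\delta)\Omega=0$. Thus $e_i\cdot\nabla_iP=0$. Apply this to $s_m$ and to $s_a$ to get the first two identities. Multiplying them by each $\gamma_p$ gives (3). ∎

### Curvature

Introduce the Gram matrix of the $\tau^{am}$, its partial transpose and its traces:
$$G_{ambn}=\langle\tau^{am},\tau^{bn}\rangle,\quad G'_{ambn}=G_{anbm},\quad U_{ab}=G_{ambm},\quad N_{mn}=G_{aman},\quad u=G_{amam}=\tfrac12|T|^2 .$$
Put also
$$\Sigma_{ambn}=r_{ambn}+G_{ambn},\qquad D_{am}=\operatorname{div}\tau^{am}.$$

**Lemma 2.** *We have $\Sigma_{aman}=0$, $\Sigma_{ambm}=0$, $D_{am}=2r_{abbm}$ and $\Sigma_{ambn}=\Sigma_{anbm}$.*

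*Proof.* The Codazzi equation for $V\subset S^+$ reads $\mathcal RE_{am}=-d\tau^{am}$. Pairing it with $E_{pq}$ gives $r_{ampq}=\langle E_{pq}\nabla_i\tau^{am},e_i\rangle$. Therefore
$$\operatorname{div}(E_{pq}\tau^{am})=r_{ampq}-\langle\tau^{am},(\nabla_iE_{pq})e_i\rangle .$$
By (2) and (3),
$$(\nabla_iE_{bc})e_i=0,\qquad(\nabla_iE_{nk})e_i=0,\qquad(\nabla_iE_{bn})e_i=E_{mn}\tau^{bm}-E_{ba}\tau^{an}=-\tau^{bn}.\tag{4}$$
Hence
$$\operatorname{div}(E_{bc}\tau^{am})=r_{ambc},\qquad \operatorname{div}(E_{nk}\tau^{am})=r_{amnk},\qquad \operatorname{div}(E_{bn}\tau^{am})=\Sigma_{ambn}.\tag{5}$$
Taking the divergence of (3) now gives the first three claims.

For the last claim, since $\Sigma_{ambn}=\Sigma_{bnam}$, it suffices after relabelling to show $\Sigma_{1425}=\Sigma_{1524}$. Lemma 1 gives
$$\gamma_1\tau^{2m}-\gamma_2\tau^{1m}=-\gamma_1\gamma_2\gamma_3\tau^{3m},\qquad \gamma_4\tau^{35}-\gamma_5\tau^{34}=-\gamma_4\gamma_5(\gamma_6\tau^{36}+\gamma_7\tau^{37}+\gamma_8\tau^{38}).$$
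Combining these,
$$\gamma_4(\gamma_1\tau^{25}-\gamma_2\tau^{15})-\gamma_5(\gamma_1\tau^{24}-\gamma_2\tau^{14})=-\gamma_1\cdots\gamma_5(\gamma_6\tau^{36}+\gamma_7\tau^{37}+\gamma_8\tau^{38}).$$
Since $\gamma_1\cdots\gamma_8=\pm1$, this says
$$E_{14}\tau^{25}-E_{24}\tau^{15}-E_{15}\tau^{24}+E_{25}\tau^{14}=\pm(E_{78}\tau^{36}+E_{86}\tau^{37}+E_{67}\tau^{38}).$$
Take the divergence. By (5) and the Bianchi identity,
$$2(\Sigma_{1425}-\Sigma_{1524})=\pm(r_{3678}+r_{3786}+r_{3867})=0.\qquad∎$$

Put $C_{pq}=r_{pbqb}$. Lemma 2, the Einstein condition and the Bianchi identity give
$$C_{ab}=\lambda\delta_{ab}+U_{ab},\qquad C_{am}=-\tfrac12D_{am},\qquad C_{mn}=-N_{mn},\tag{6}$$
$$r_{ambn}=(\Sigma-G)_{ambn},\qquad r_{anbm}=(\Sigma-G')_{ambn},\qquad r_{abmn}=(G'-G)_{ambn}.\tag{7}$$

## 3. The first identity and the case $\lambda\ge0$

**Proposition 3.**
$$\int_M\Big(\lambda u+\tfrac12|D|^2+|\Sigma|^2+|G|^2+|U|^2+|N|^2-2\langle G,G'\rangle\Big)=0.\tag{I}$$

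*Proof.* Pair $\Delta r=2\lambda r-Q$ with $P_{pv}P_{qw}$ and move the Laplacian across:
$$\int_M\big(2\lambda C_{aa}-Q_{abab}\big)=\int_M\big(2\langle C,\Delta P\rangle+2r_{pqvw}\nabla_iP_{pv}\nabla_iP_{qw}\big).\tag{8}$$

Differentiating the formula for $\nabla P$ shows that $\Delta P$ has blocks $-2U_{ab}$, $D_{am}$ and $2N_{mn}$. So by (6),
$$\Delta P=2\lambda P-2C .$$
The formula for $\nabla P$ also gives
$$r_{pqvw}\nabla_iP_{pv}\nabla_iP_{qw}=2G_{ambn}(r_{abmn}-r_{anbm}).$$

Next, square the Bianchi identity $r_{abpq}=r_{apbq}-r_{bpaq}$ and use it to eliminate the last term of (1):
$$\tfrac12Q_{abab}=|C|^2+\sum r_{abpq}^2-\sum r_{apbq}^2=|C|^2+\sum r_{abmn}^2-\sum r_{ambn}^2 .$$
The second equality holds because the terms with $p\le3$ or $q\le3$ contribute equally to the two sums.

Thus (8) becomes
$$\int_M\Big(\big[|C|^2-\lambda C_{aa}\big]+\Big[\sum r_{ambn}^2-\sum r_{abmn}^2+2G_{ambn}(r_{anbm}-r_{abmn})\Big]\Big)=0 .$$
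By (6), the first bracket is $\lambda u+\frac12|D|^2+|U|^2+|N|^2$. By (7) and $|G'|=|G|$, the second is
$$|\Sigma-G|^2-|G'-G|^2+2\langle G,\Sigma+G-2G'\rangle=|\Sigma|^2+|G|^2-2\langle G,G'\rangle .\qquad∎$$

**Proof of Theorem A for $\lambda\ge0$.** Expanding the right-hand sides shows that
$$|N|^2-\langle G,G'\rangle=\sum_{a,b}\Big|\sum_m\tau^{am}\wedge\tau^{bm}\Big|^2,\qquad |U|^2-\langle G,G'\rangle=\sum_{m,n}\Big|\sum_a\tau^{am}\wedge\tau^{an}\Big|^2 .$$
So (I) gives $\int_M(\lambda u+|G|^2)\le0$. If $\lambda\ge0$, then $G=0$, and hence $T=0$. ∎

## 4. The second identity and the pinching statement

Put $E_1=E_{23}$, $E_2=E_{31}$, $E_3=E_{12}$ and $J_a=2E_a$. Then $[E_a,E_b]=\epsilon_{abc}E_c$, and the $J_a$ satisfy the quaternion relations on $TM$. Since $J_a=-\gamma_1\gamma_2\gamma_3\gamma_a$, Lemma 1 gives
$$J_a\tau^{am}=0,\qquad J_a\tau^{bm}-J_b\tau^{am}=-\epsilon_{abc}\tau^{cm}.\tag{9}$$

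A 2-form with values in $\Lambda^2V$ can be written $\phi=\phi_c\otimes E_c$. Split each 2-form $\phi_c$ along $\Lambda^2V\oplus(V\wedge W)\oplus\Lambda^2W$. The first two parts of $\phi$ are recorded by the $3\times3$ matrices
$$\phi^0_{ce}=\langle\phi_c,E_e\rangle,\qquad \phi^m_{ce}=\langle\phi_c,E_{em}\rangle .$$
We write $\phi^\perp$ for the whole $V\wedge W$ part.

Define $(L\phi)_c=\epsilon_{abc}[E_a,\phi_b]$. Since $E_as_d=\epsilon_{ade}s_e$, the operator $L$ acts on each of these six matrices by $A\mapsto(\operatorname{tr}A)\mathrm{Id}-A^t$. It kills the $\Lambda^2W$ part. In particular, $L$ is symmetric.

We need three such forms:
$$\eta_c=E_c,\qquad \rho_c=\mathcal RE_c,\qquad B_c=\tfrac12\epsilon_{cde}\,\tau^{dm}\wedge\tau^{em}.$$
Let $\sigma^m$ be the symmetric part of the matrix $\rho^m$.

**Proposition 4.**
$$\int_M\Big(\lambda u+\tfrac12|D|^2-4|\sigma|^2+u^2-2|U|^2+2|N|^2-2|G|^2-2\langle G,G'\rangle\Big)=0.\tag{II}$$

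*Proof.* Use $\nabla$ on forms and $\nabla^c$ on the coefficient bundle $\Lambda^2V$. By the Gauss equation, the curvature of $V$ is $-F$, where $F=\rho+B$. We have $dF=0$ by the second Bianchi identity, and $\delta\eta=0$ by (4). Hence
$$\int_M\langle F,(d\delta+\delta d)\eta\rangle=0.\tag{10}$$

In the Weitzenböck formula for bundle-valued forms [BL, §3], the curvature $R'$ of the coefficient bundle contributes $\sum_{i<j}\operatorname{ad}(e_i\wedge e_j)\otimes R'(e_i,e_j)$. So here the formula reads
$$(d\delta+\delta d)\eta=Z-LF,\qquad Z=\nabla^*\nabla\eta+2\lambda\eta-2\rho .$$

*The form $Z$.* Differentiating $E_3=s_1\wedge s_2$ twice by (2) gives
$$(\nabla^*\nabla\eta)_3=uE_3-U_{3b}E_b+\epsilon_{3ae}D_{am}E_{em}-2G_{1m2n}E_{mn},$$
and similarly for cyclic permutations. We read off the three parts of $Z$.

- By (7), the $\Lambda^2W$ part of $\rho_3$ is $\frac12r_{12mn}E_{mn}=-G_{1m2n}E_{mn}$. So $Z$ has no $\Lambda^2W$ part.
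- By (6), $(L\rho^0)_{ab}=r_{acbc}=\lambda\delta_{ab}+U_{ab}$. So $\rho^0=\frac12(\lambda+u)\mathrm{Id}-U$, and $Z^0=\lambda\,\mathrm{Id}+U=L\rho^0$.
- The Bianchi identity gives $\operatorname{tr}\rho^m=0$. Lemma 2 gives $\epsilon_{cae}D_{am}=2(\rho^m_{ce}-\rho^m_{ec})$. So $Z^m=-2(\rho^m)^t=2L\rho^m$.

Thus $Z-LF=L\rho^\perp-LB$. As $L$ is symmetric, the integrand of (10) is
$$\langle\rho^\perp,L\rho^\perp\rangle-\langle\lambda\,\mathrm{Id}+U,B^0\rangle-\langle B,LB\rangle.\tag{11}$$
The last item above also gives
$$\langle\rho^\perp,L\rho^\perp\rangle=-\rho^m_{ce}\rho^m_{ec}=\tfrac18|D|^2-|\sigma|^2 .$$

*The terms in $B$.* By (9), we have $J_a\tau^{cm}=J_c\tau^{am}-\epsilon_{acf}\tau^{fm}$ and $\epsilon_{cde}J_c\tau^{dn}=-\tau^{en}$. Therefore
$$\epsilon_{cde}\langle J_a\tau^{cm},\tau^{dn}\rangle=G_{amen}+G'_{amen}-\delta_{ae}N_{mn}.\tag{12}$$
Tracing over $m=n$ gives $B^0=\frac12U-\frac14u\,\mathrm{Id}$. So
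$$\langle\lambda\,\mathrm{Id}+U,B^0\rangle=\tfrac14\big(2|U|^2-u^2-\lambda u\big).$$
By (9) again, $(LB)_c=[E_a,\tau^{cm}\wedge\tau^{am}]=\frac12(J_a\tau^{cm})\wedge\tau^{am}$. So (12) gives
$$\langle B,LB\rangle=\tfrac12\epsilon_{cde}\langle J_a\tau^{cm},\tau^{dn}\rangle G_{amen}=\tfrac12\big(|G|^2+\langle G,G'\rangle-|N|^2\big).$$
Substitute these three values in (11) and multiply by 4. ∎

**End of the proof of Theorem A.** Twice (I) minus (II) is
$$\int_M\Big(\lambda u+\tfrac12|D|^2+2|\Sigma|^2+4|\sigma|^2+4|G|^2-2\langle G,G'\rangle+4|U|^2-u^2\Big)=0 .$$
The symmetric matrices $U$ and $G$ have trace $u$ and ranks at most 3 and 8. Hence $|U|^2\ge u^2/3$ and $|G|^2\ge u^2/8$. Also $\langle G,G'\rangle\le|G|^2$. Since $\frac14+\frac43-1=\frac7{12}$, we obtain
$$0\ \ge\ \int_M\Big(\lambda u+\tfrac7{12}u^2\Big)=\frac12\int_M\Big(\lambda+\tfrac7{24}|T|^2\Big)|T|^2 .$$
Under the pinching hypothesis, this forces $T=0$. ∎

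## 5. Proof of Theorem B

Subtracting (II) from (I) eliminates $\lambda$:
$$\int_M\Big(|\Sigma|^2+4|\sigma|^2+3\big|U-\tfrac u3\mathrm{Id}\big|^2+3\sum\big(G_{ambn}-\tfrac13\delta_{ab}N_{mn}\big)^2\Big)=0 .$$
Therefore
$$\Sigma=0,\qquad\sigma=0,\qquad G_{ambn}=\tfrac13\delta_{ab}N_{mn}.\tag{13}$$
Suppose that $T\ne0$ on some small open set. We derive a contradiction there.

### Step 1. A normal form for $T$

We have $3\operatorname{rank}N=\operatorname{rank}G\le8$, and $\gamma_m\tau^{am}=0$ excludes $\operatorname{rank}N=1$. So $N$ has rank 2. Write $W=W_2\oplus W_3$ orthogonally, with $W_3=\ker N$, and take $s_4,s_5\in W_2$. Put $I=2E_{45}$ and $x^a=\tau^{a4}$. Then $\tau^{ak}=0$ for $k\ge6$, and $\tau^{a5}=-Ix^a$ by (3).

Regard $TM$ as a complex bundle by means of $I$, with Hermitian form $h(X,Y)=\langle X,Y\rangle+i\langle X,IY\rangle$. The $J_a$ are complex-linear. They have complex trace zero, being commutators. By (13),
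$$h(x^a,x^b)=\kappa\delta_{ab},\qquad\kappa=u/6>0.\tag{14}$$

Fix a point and a unit vector $\xi$ that is $h$-orthogonal to the $x^a$. By (9) and (14), $\sum_ah(J_bx^a,x^a)=0$. Since $J_b$ is trace-free, $h(J_b\xi,\xi)=0$. So $\xi,J_1\xi,J_2\xi,J_3\xi$ is a unitary basis.

Write $x^a=\zeta_{ab}J_b\xi$. The relation $J_ax^a=0$ says that $\zeta$ is symmetric and trace-free. Then (14) gives $\zeta\bar\zeta=\kappa\,\mathrm{Id}$, so the real and imaginary parts of $\zeta$ commute. After rotating the frame of $V$, we thus have
$$x^a=\zeta_aJ_a\xi\ \ \text{(no sum)},\qquad|\zeta_a|^2=\kappa,\qquad\zeta_1+\zeta_2+\zeta_3=0.\tag{15}$$
Any two of the $\zeta_a$ are linearly independent over $\mathbb R$. Hence the nine vectors $J_bx^a$ span the tangent space over $\mathbb R$. For each fixed $n$, so do the nine vectors $E_{bn}x^a$, because $2E_{bn}=\pm\gamma_n\gamma_1\gamma_2\gamma_3J_b$.

### Step 2. $W_3$ is parallel

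Define endomorphisms $H^{am}$ of $TM$ by $\nabla^c_XT=H^{am}X\otimes E_{am}$. The vectors $H^{am}X$ satisfy the same linear relations (3) and (9) as the $\tau^{am}$. Since $T(e_i)e_i=E_{am}\tau^{am}=0$, the connections $\nabla$ and $\nabla^c$ have the same divergence. So (5) and (13) give, for real traces,
$$\operatorname{tr}(E_{bc}H^{am})=r_{ambc},\qquad\operatorname{tr}(E_{nk}H^{am})=r_{amnk},\qquad\operatorname{tr}(E_{bn}H^{am})=0.\tag{16}$$

Fix $k\ge6$. In a frame adapted to $W_2\oplus W_3$, put $\theta=\langle\nabla s_4,s_k\rangle$ and $\theta'=\langle\nabla s_5,s_k\rangle$. Then
$$H^{ak}X=\theta(X)x^a-\theta'(X)Ix^a .$$
Now $I$ commutes with $E_{b6}$ and anticommutes with $E_{b4}$. So the last equation of (16) gives
$$\langle\theta+I\theta',E_{b6}x^a\rangle=0,\qquad\langle\theta-I\theta',E_{b4}x^a\rangle=0 .$$
By Step 1, $\theta=\theta'=0$. Thus $H^{ak}=0$, $\nabla^cI=0$, and $W_3$ is $\nabla$-parallel. The curvature therefore preserves $W_3$. With the Bianchi identity, this gives
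$$r_{vwpk}=0\qquad\text{for }v,w\le5<k\text{ and all }p.\tag{17}$$

### Step 3. $\nabla^cT=0$

Put $H^a=H^{a4}$, so that $H^{a5}=-IH^a$. Split $H^a=K^a+A^a$ into its complex-linear and antilinear parts. By (9), $J_aK^a=0$ and $J_aA^a=0$.

By (16) and (17), the skew parts of $H^a$ and $IH^a$ lie in the real span of $I,J_1,J_2,J_3$. Hence $A^a$ is symmetric, and $K^a=z^a+t^{ac}J_c$ with complex coefficients. By (16), $\sigma=0$ says that the matrix $t$ is skew. So
$$K^a=z^a+\epsilon_{abc}y^bJ_c\qquad\text{for some }z,y\in\mathbb C^3 .$$

Differentiate (14) along $X$ and take the part that is complex-linear in $X$. For a complex-linear form $\ell$, we get
$$h(K^aX,x^b)+h(x^a,A^bX)=\delta_{ab}\,\ell(X).\tag{18}$$
Since $A^b$ is symmetric and antilinear, $h(Y,A^bX)$ is symmetric in $X$ and $Y$. So the second term drops out when we put $X=x^c$ and contract with $\epsilon_{acf}$. Moreover,
$$\epsilon_{acf}K^ax^c=\epsilon_{acf}z^ax^c+y^cJ_fx^c .$$
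It follows that $y^ch(J_fx^c,x^b)$ is skew in $f$ and $b$. For $(f,b)=(1,2)$, by (15), this says $y^3\zeta_3(\bar\zeta_1-\bar\zeta_2)=0$. So $y^3=0$, and likewise $y^1=y^2=0$. Then $J_aK^a=0$ gives $z=0$.

Now (18) reads $h(X,A^bx^a)=\delta_{ab}\ell(X)$. So $A^bx^a=\delta_{ab}\nu$ for some vector $\nu$, and $J_bA^b=0$ gives $\nu=0$. Thus the symmetric map $A^b$ vanishes on $(\mathbb C\xi)^\perp$, and $A^b\xi=\alpha^b\xi$ for some $\alpha^b\in\mathbb C$. Finally, $\alpha^bJ_b\xi=0$ gives $\alpha=0$. Hence $H^a=0$.

### Step 4. The contradiction

By Step 2, the curvature of $\nabla^c$ on any pair of vectors has the form $\Phi+\varphi E_{45}+\Psi$, with $\Phi\in\Lambda^2V$, $\varphi\in\mathbb R$ and $\Psi\in\Lambda^2W_3$. By Step 3, it annihilates $T=\tau^{am}\otimes E_{am}$. The coefficient of $E_{a4}$ in this equation is
$$(\Phi+\Psi)x^a+\langle\Phi s_b,s_a\rangle x^b+\tfrac32\varphi Ix^a=0.\tag{19}$$

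In the unitary basis $\xi,J_1\xi,J_2\xi,J_3\xi$, the map $\Phi$ has zero diagonal, being a combination of the $J_b$. So does $\Psi$. Indeed, it commutes with the $J_b$, so its four diagonal entries are equal, and its complex trace vanishes because $\mathfrak{so}(W_3)$ is perfect.

Pairing (19) with $x^a$ under $h$ therefore gives $\varphi=0$. So $W_2$ is flat, and the Gauss equation yields
$$\mathcal RE_{45}=-\tau^{a4}\wedge\tau^{a5}=\sum_ax^a\wedge Ix^a .$$
By (14), this 2-form has rank 6.

On the other hand, $r_{45ab}=0$ by (7) and (13), $r_{45am}=0$ by (16) and Step 3, and $r_{45pk}=0$ for $k\ge6$ by (17). So $\mathcal RE_{45}$ is a multiple of $I$, and has rank 0 or 8. This contradiction shows that $T=0$ everywhere. ∎
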